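# Rare resonances and the continuum limit of the Anderson Hamiltonian in dimensions four and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the lattice Anderson Hamiltonian with Gaussian disorder in the logarithmic weak coupling limit, without expanding in the coupling. In every supercritical dimension $d\ge5$ we prove a sharp phase transition, located at half of a discrete Sobolev constant. Below it, the renormalised resolvent converges to that of the Laplacian. Above it, the resolvent vanishes for every choice of renormalisation. At the transition, the mean resolvent converges to that of a damped Laplacian and the Green's function has Cauchy fluctuations. On $\mathbb Z^d$ we determine the exponential order of the damping rate at the band edge, and we prove localisation up to an exponentially small distance from the edge. In $d=4$ we show that the resolvent already vanishes at couplings strictly below the value $\sqrt2\pi$ suggested by perturbation theory.

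*Keywords.* Anderson model; critical and supercritical SPDEs; weak coupling; localisation.

*MSC classification.* Primary: 60H25. Secondary: 82B44, 35R60.

## 1 Introduction and main results

We consider the Anderson Hamiltonian

$$H=-\Delta+gV\qquad\text{on }\ell^2(\Lambda_L),\qquad \Lambda_L=(\mathbb Z/L\mathbb Z)^d,\quad \Lambda_\infty=\mathbb Z^d,$$

where the $V(x)$ are independent standard Gaussians. With mesh $\varepsilon=1/L$, the operator $L^2H$ discretises $-\Delta+\lambda_\varepsilon\xi$ on the unit torus. Here $\xi$ is white noise and $\lambda_\varepsilon=g\,\varepsilon^{(d-4)/2}$.

For $d\le3$ the white noise operator exists after renormalisation [AC15, Lab19]. Dimension four is scaling critical. There, for mollified noise, Gabriel and Rosati [GR26] studied the weak coupling regime

$$g\to0,\qquad g^2\log L\to\hat\lambda^2 .\tag{1.1}$$

They proved that each term of the renormalised expansion has a Gaussian limit, and that these limits are summable for $\hat\lambda<\sqrt2\pi$. Deng and Shen [DS26] proved the corresponding theorem for the actual Green's function when $\hat\lambda$ is small. In $d\ge5$, homogenisation results such as [Bal10, BFK16] concern couplings $g$ that vanish like a power of $1/L$.

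The motivation of [GR26] is broader. In dimensions $d\ge4$, when does the operator stop being a perturbation of the Laplacian? Is there a nontrivial limit at that point, and how is it related to localisation? We address these questions for the lattice model. The answers involve the Sobolev constant and an associated small number,

$$\sigma=\sigma_d=\inf_{u}\frac{\langle u,-\Delta u\rangle}{\|u\|_4^2},\qquad \rho=\exp\Big(-\frac{\sigma^2}{2g^2}\Big),$$

where $u$ ranges over the nonzero finitely supported functions on $\mathbb Z^d$. For $d\ge4$ we have $0<\sigma\le2d$. A potential can bind a state only if its $\ell^2$ norm exceeds $\sigma$, so $\rho$ is roughly the density of places where the disorder binds one. It is invisible at every order of perturbation theory.

Below, $f$ is a trigonometric polynomial on the unit torus, identified with $L^{-d/2}f(\cdot/L)\in\ell^2(\Lambda_L)$, and $z\in\mathbb C_+=\{\operatorname{Im}z>0\}$.

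**Theorem 1.1.** *Let $d\ge5$ and assume (1.1) with $\hat\lambda\in(0,\infty]$.*

1. *If $\hat\lambda<\sigma/2$, there are real constants $c_L$ such that, for all $f$ and $z$,*
$$\|(L^2H-c_L-z)^{-1}f-(-\Delta-z)^{-1}f\|\to0\quad\text{in probability}.$$
2. *If $\hat\lambda>\sigma/2$, then for every real sequence $c_L$ and all $f$ and $z$,*
$$\|(L^2H-c_L-z)^{-1}f\|\to0\quad\text{in probability}.$$

At the threshold there is a one-parameter family of nontrivial limits.

**Theorem 1.2.** *Let $d\ge5$ and $\gamma>0$. There are couplings $g_L$ satisfying (1.1) with $\hat\lambda=\sigma/2$, and constants $c_L$, such that*

$$\mathbb E\langle f,(L^2H-c_L-z)^{-1}f\rangle\to F_\gamma(z):=\langle f,(-\Delta-z-i\gamma)^{-1}f\rangle .$$

*Moreover, let $E$ be a real random variable with a density, independent of $V$. Then, jointly with $E$,*

$$\langle f,(L^2H-c_L-E)^{-1}f\rangle\to\operatorname{Re}F_\gamma(E)+\mathcal C\operatorname{Im}F_\gamma(E)\quad\text{in law},$$

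*where $\mathcal C$ is a standard Cauchy variable independent of $E$.*

Thus Gaussian noise produces a non-Gaussian limit in every supercritical dimension. The same mechanism governs the band edge in infinite volume.

**Theorem 1.3.** *Let $d\ge5$ and $L=\infty$. There are $E_*(g)\in\mathbb R$ and $\Gamma(g)=\rho^{1+o(1)}$ with the following properties as $g\to0$.*

1. *For all $k\in\mathbb R^d$ and $t\in\mathbb R$,*
$$\sum_x e^{-i\sqrt\Gamma k\cdot x}\,\mathbb E\big[e^{-it(H-E_*)/\Gamma}(x,0)\big]\to e^{-it|k|^2-|t|}.$$
2. *For every $\kappa>0$ and all small $g$, the spectrum of $H$ in $(-\infty,E_*-\Gamma^{1-\kappa}]$ is almost surely pure point, with exponentially decaying eigenfunctions.*

The weak disorder localisation results that we know [Aiz94, Wan01, Klo02, Elg09] stop at a distance from the edge that is polynomial in $g$. We expect the exponent $\sigma^2/2$ in part 2 to be optimal. Indeed, part 1 indicates that at energy $E_*+K\Gamma$ a wave travels of order $K$ wavelengths before it is scattered.

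Finally, we return to the critical dimension.

**Theorem 1.4.** *Let $d=4$ and assume (1.1) with $\hat\lambda\in(\sigma_4/2,\infty]$. Then the conclusion of Theorem 1.1(2) holds.*

Since $\sigma_4/2\le4<\sqrt2\pi$, the pole of the effective variance found in [GR26] cannot be the critical coupling of the lattice model. This does not contradict the prediction of [GR26] for mollified noise, where the relevant Sobolev constant is larger.

Several questions remain open. We do not prove delocalisation, or the converse of Theorem 1.4. We always assume $g\to0$, and the Cauchy law is proved only at a randomised energy.

That rare fluctuations give an exponentially small damping at the band edge in $d>4$ was predicted by Suslov [Sus98]; see also [NHS14, SR18]. Our proof splits the potential into a background, which has a flat positive ground state, and sparse defects. The background is controlled by Gaussian concentration, in the spirit of [GO11]. The defects can resonate arbitrarily sharply. Our main observation is that an artificial damping can be placed on them at negligible cost. This is a local, approximate version of Lloyd's identity for Cauchy disorder [Llo69], and it bounds all their scattering matrices. The passage to the Cauchy law follows Aizenman and Warzel [AW15a], and localisation uses the fractional moment method [AM93, ASFH01].

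### Outline of the paper

Section 2 introduces the decomposition and states the key estimates. Section 3 deduces the main results in $d\ge5$, apart from localisation. Sections 4, 5 and 6 prove the key estimates. Section 7 treats localisation and Section 8 treats dimension four.

### Notation

On the lattice, $|x|$ is the sup distance, $\langle x\rangle=1+|x|$, $B_r(x)=\{y:|x-y|\le r\}$ and $B_r=B_r(0)$. We write $\|\cdot\|$ for the $\ell^2$ or operator norm, $\|f\|_B=\|1_Bf\|$ and $G_{BB}=1_BG1_B$. Spatial averages are denoted by $\operatorname{avg}$. The plane wave $e_k=L^{-d/2}e^{ik\cdot x}$ satisfies $-\Delta e_k=\omega(k)e_k$. The Green's function of $-\Delta$ on $\mathbb Z^d$ is $G_0$, and $X=gV$.

## 2 Background, defects and damping

In Sections 2–7 we take $d\ge5$. Unless stated otherwise, $L$ is at least a positive power of $1/\rho$, and

$$L\le L_0:=\lceil\rho^{-3}\rceil .$$

We choose first a small $\delta>0$, then a large integer $R$, and then a small $g$. Constants in $\lesssim$ may depend on $\delta$ and $R$. We write $a\lessapprox b$ if $a\le\rho^{-C\delta}b$ for small $g$, where $C$ depends only on $d$.

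An event is *very likely* if its complement has probability at most $\rho^{1000d^2/\delta}$. Each individual estimate below holds with any prescribed exponent when $R$ is large. Union bounds over polynomially many (in $1/\rho$) events are therefore harmless.

### 2.1 The decomposition

Put $\sigma_1=(1-\delta)\sigma$, $\sigma_2=(1-2\delta)\sigma$ and

$$n_y=\|X\|_{B_{2R}(y)},\qquad W(y)=X(y)\min\{1,\sigma_1/n_y\},\qquad D=X-W .$$

If $y\in B_R(x)$, then $n_y\ge\|X\|_{B_R(x)}$. Hence

$$\|W\|_{B_R(x)}\le\sigma_1\qquad\text{for all }x.\tag{2.1}$$

The map $X\mapsto W$ is Lipschitz in $\ell^2$, with a constant depending only on $d$. Indeed, a variation $\dot X$ changes $W(y)$ by at most $|\dot X(y)|+|X(y)|n_y^{-1}\|\dot X\|_{B_{2R}(y)}$. Moreover $\sum_{y\in B_{2R}(x)}X(y)^2/n_y^2\le2^d$, because the ball is covered by $2^d$ cubes of diameter $2R$.

The *background* is $H_W=-\Delta+W$. Let $E_W$ be its lowest eigenvalue and $u>0$ its ground state, normalised by $\operatorname{avg}u=1$. Set $A=H_W-E_W$.

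Next, define

$$\kappa_y=g^{-4}\Big(\big\|(|X|-g)_+\big\|_{B_{2R}(y)}-\sigma_2\Big)_+ .$$

Given $V$, let $b_y\in\{0,1\}$ be independent with $\mathbb P(b_y=1\mid V)=1-e^{-\kappa_y}$. The *defect set* is $\mathcal D=\{b=1\}$. The *damped operator* is $H-i\theta b$, where $\theta=\rho^{20\delta}$.

**Lemma 2.1.** *Very likely, $\|X\|_\infty\lesssim1$, $\operatorname{supp}D\subset\mathcal D$, and*

$$|\mathcal D\cap B_t(x)|\lesssim g^{-2}+\rho^{1-5\delta}t^d\qquad\text{for all }x,t.\tag{2.2}$$

*Proof.* The first claim is a Gaussian tail bound. If $D(y)\ne0$, then $n_y>\sigma_1$ and so $\kappa_y\ge g^{-3}$, which gives the second. Finally, $b$ has range of dependence $4R$, and $\mathbb P(b_y=1)\le\mathbb P(n_y\ge\sigma_2)\le\rho^{1-5\delta}$. Chernoff's bound on each of boundedly many sublattices gives (2.2). ∎

### 2.2 The key estimates

The first two statements, proved in Section 4, say that the background behaves like the Laplacian.

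**Proposition 2.2.** *There is a deterministic $\bar E$ such that, very likely, $1\lesssim u\lesssim1$, $|E_W-\bar E|\le\rho^{-\delta}L^{-d/2}$, and*

$$0\le(A+\mu)^{-1}(x,y)\lesssim\langle x-y\rangle^{2-d}e^{-c\sqrt\mu|x-y|}\qquad(L^{-2}\le\mu\le1).\tag{2.3}$$

**Lemma 2.3.** *Let $\eta>0$, let $|k|^2,|k'|^2=O(\eta)$, and let $\zeta$ range over a compact subset of $\mathbb C_+$. Then, uniformly in $\zeta$ and in probability,*

$$\eta\,\big\langle e_{k'},\big[(A-\eta\zeta)^{-1}-(-\Delta-\eta\zeta)^{-1}\big]e_k\big\rangle\to0 .$$

The next two, proved in Section 5, control resonances. We write $H_\Omega$ for the restriction of $H$ to $\ell^2(\Omega)$.

**Lemma 2.4.** *Let $\psi=(H_\Omega-z)^{-1}f$, with $\Omega\subset\Lambda_L$ and $f$ deterministic. Suppose that $s\in(0,1)$ and $z\in\mathbb C_+$, or that $s=1$ and $\operatorname{Im}z\ge\rho^2$. Then*

$$\mathbb E|D(y)\psi(y)|^s\le\rho^{1-5\delta}\sum_{y'\in B_{2R}(y)}\mathbb E|\psi(y')|^s .$$

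**Proposition 2.5.** *Let $K$ be deterministic with $\operatorname{Im}K\le-\eta\le-\rho^2$, and let $\|f\|=1$. Then $F_s=\langle f,(K+X-isb)^{-1}f\rangle$ satisfies*

$$|\mathbb EF_\theta-\mathbb EF_0|\le\theta\rho^{1-5\delta}\eta^{-2}.$$

The last, proved in Section 6, says that damped defects act as a complex constant.

**Proposition 2.6.** *Let $L\ge\rho^{-0.47}$ and $c_0=1/(16d)$. There is a deterministic $\Sigma=m-i\Gamma$ with $|\Sigma|\lessapprox\rho$ and $\Gamma\ge\rho^{1+5\delta}$ such that the following holds. Put $E_*=\bar E+m$ and $z=E_*+\Gamma\zeta$, with $\zeta$ in a compact subset of $\mathbb C_+$. Very likely, for all unit vectors $f$,*

$$\big|\langle f,(H-i\theta b-z)^{-1}f\rangle-\langle f,(H_W+\Sigma-z)^{-1}f\rangle\big|\lessapprox\rho^{-1+c_0}.$$

## 3 Proof of the main results

All limits below hold along arbitrary sequences with $g\to0$. The constants $E_*$ and $\Gamma$ may depend on $L$.

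**Proposition 3.1.** *Let $\rho^{-0.47}\le L\le L_0$. Let $f$ be a unit vector in the span of boundedly many $e_k$ with $|k|^2=O(\Gamma)$. Set*

$$F=\Gamma\langle f,(H-E_*-\Gamma\zeta)^{-1}f\rangle,\qquad \bar F=\Gamma\langle f,(-\Delta-\Gamma\zeta-i\Gamma)^{-1}f\rangle .$$

*For $\zeta$ in a compact subset of $\mathbb C_+$ and bounded $\alpha$ with $\operatorname{Im}\alpha\ge0$,*

$$\mathbb E\,\frac{F}{1-\alpha F}-\frac{\bar F}{1-\alpha\bar F}\to0 .$$

*Proof.* The quantity $F/(1-\alpha F)$ is obtained from $F$ by adding $-\alpha\Gamma|f\rangle\langle f|$ to $H$. In particular, it is bounded by $1/\operatorname{Im}\zeta$. By Proposition 2.5, replacing $H$ by $H-i\theta b$ changes its mean by $O(\theta\rho^{1-5\delta}/\Gamma)=O(\rho^{10\delta})$.

For the damped operator, $F-\bar F\to0$ in probability. This follows from Proposition 2.6 and Lemma 2.3, since $\delta$ is small and $|E_W-\bar E|=o(\Gamma)$. Bounded convergence concludes the proof. ∎

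Let $\nu_{L,k}$ be the mean spectral measure of $e_k$. Its Fourier transform is

$$a_L(k,t)=\sum_xe^{-ik\cdot x}\,\mathbb E\,e^{-itH}(x,0),$$

and this formula defines $\nu_{\infty,k}$ as well. For $L>L_0$, including $L=\infty$, we use the constants $E_*$ and $\Gamma$ of the torus $\Lambda_{L_0}$.

**Corollary 3.2.** *Let $\rho^{-0.47}\le L\le\infty$ and $k/\sqrt\Gamma\to k_0$. Under $\nu_{L,k}$, the law of $(E-E_*)/\Gamma$ converges to that of $|k_0|^2+\mathcal C$. Moreover, $\Gamma=\rho^{1+o(1)}$.*

*Proof.* For $L\le L_0$, take $\alpha=0$ in Proposition 3.1. The limit $1/(|k_0|^2-\zeta-i)$ is the Stieltjes transform of the stated law.

For larger $L$, expand $e^{-itH}$ in the hopping term. A path with $n$ steps has mean weight of modulus at most $|t|^n/n!$. If $n<L$, this weight is the same on $\Lambda_L$ as on $\mathbb Z^d$. Hence $a_L-a_\infty\to0$ uniformly for $L\ge L_0$ and $|t|\le\rho^{-2}$. Changing $k$ amounts to changing the hopping phases, so Duhamel's formula gives $|a_\infty(k,t)-a_\infty(k',t)|\lesssim|t||k-k'|$. We may therefore replace $k$ by a nearest wave vector of $\Lambda_{L_0}$, and the convergence follows.

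The convergence holds for every small $\delta$. By convergence of types, different choices of $\delta$ give asymptotically equal $\Gamma$, and values of $E_*$ that differ by $o(\Gamma)$. Since $\rho^{1+5\delta}\le\Gamma\lessapprox\rho$ for each $\delta$, we get $\Gamma=\rho^{1+o(1)}$. ∎

This proves Theorem 1.3(1).

*Proof of Theorem 1.1.* Suppose first that $\hat\lambda>\sigma/2$. Then $L^2\Gamma\to\infty$. For $|k|\lesssim1/L$, Corollary 3.2 shows that $\nu_{L,k}$ gives mass $o(1)$ to intervals of length $O(L^{-2})$, uniformly in their position. Hence $\mathbb E\|(L^2H-c_L-z)^{-1}e_k\|^2\to0$ for all $c_L$.

Now let $\hat\lambda<\sigma/2$. Choose $\delta$ so small that $L^2\rho^{1-5\delta}\to0$ and $\rho^{-\delta}L^{-1/2}\to0$. Put $c_L=L^2\bar E$, $z'=\bar E+z/L^2$, and

$$\psi=(H-z')^{-1}f,\qquad v=(H_W-\bar z')^{-1}f .$$

With $\Pi=(1+L^2A)^{-1}$ we have $v=L^2\Pi f+O(1)\Pi v$, where $O(1)$ is a scalar. By (2.3), $\Pi$ is bounded on $\ell^\infty$ and $\Pi^d(x,y)\lesssim L^{-d}$. Iterating $d$ times gives $\|v\|_\infty\lesssim L^{2-d/2}$ on the event of Proposition 2.2.

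We have $\langle f,\psi\rangle-\langle v,f\rangle=-\langle v,D\psi\rangle$. By Lemma 2.4, the mean modulus of this difference on that event is

$$\lesssim L^{2-d/2}\rho^{1-5\delta}\,\mathbb E\|\psi\|_1\lesssim\rho^{1-5\delta}L^4=o(L^2).$$

Lemma 2.3 now gives convergence in probability of the matrix elements of the resolvent. Convergence in norm follows from the identity $\|Gf\|^2=\operatorname{Im}\langle f,Gf\rangle/\operatorname{Im}z$, valid for the resolvent $G$ of a self-adjoint operator. ∎

*Proof of Theorem 1.2.* Consider those $g$ for which $\rho^{-0.48}\le L\le\rho^{-0.52}$. The quantity

$$\sup_{E\in\mathbb R}\operatorname{Im}\mathbb E\langle e_0,(L^2H-E-i)^{-1}e_0\rangle$$

is continuous in $g$. By Corollary 3.2 it equals $(1+L^2\Gamma)^{-1}+o(1)$, so it tends to $1$ and to $0$ at the two ends of the range. Choose $g_L$ at which it equals $(1+\gamma)^{-1}$. Then $L^2\Gamma\to\gamma$, which forces $\hat\lambda=\sigma/2$.

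Put $c_L=L^2E_*$ and $F_L(z)=\langle f,(L^2H-c_L-z)^{-1}f\rangle$. Let $\Phi_\alpha(F)=F/(1-\alpha F)$. Proposition 3.1 gives

$$\mathbb E\,\Phi_\alpha(F_L(z))\to\Phi_\alpha(F_\gamma(z))\qquad(z\in\mathbb C_+).$$

The case $\alpha=0$ is the first claim.

For $\alpha\in\mathbb C_+$, these functions of $z$ are analytic and bounded by $1/\operatorname{Im}\alpha$. Their boundary values therefore converge weakly-$*$ in $L^\infty(\mathbb R)$. By Poisson's formula, $\Phi_\alpha(F_\gamma(E))$ is the mean of $\Phi_\alpha(\operatorname{Re}F_\gamma(E)+\mathcal C\operatorname{Im}F_\gamma(E))$ over $\mathcal C$. Finally, the means of the $\Phi_\alpha$ determine the Stieltjes transform of a law on $\mathbb R$, and hence determine weak convergence. ∎

## 4 The background

Up to and including Lemma 4.3, constants do not depend on $R$. Let $S_t$ be the random walk with generator $\Delta$, with expectation $\mathsf E_x$.

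**Lemma 4.1.** *If $P\ge0$ on $\mathbb Z^d$ and $\|P\|\le(1-\delta^2)\sigma$, then $\sup_x\mathsf E_x\exp\int_0^\infty P(S_t)\,dt\lesssim1$.*

*Proof.* The expectation equals $\sum_n(G_0P)^n1$. By the definition of $\sigma$, we have $\|G_0\|_{4/3\to4}\le1/\sigma$, and so $\|G_0P\|_{4\to4}\le1-\delta^2$.

Since $d\ge5$, we also have $G_0\in\ell^{7/4}$. By the inequalities of Hölder and Young, $G_0P$ maps $\ell^q$ to $\ell^{q'}$ with $1/q'=1/q+1/14$, whenever $q\ge2$. Thus $(G_0P)^41$ is bounded in $\ell^4$, and the series converges geometrically. ∎

Let $\mathfrak e$ be the exit time from $B_R(x)$, and put

$$\bar u(x)=\mathsf E_xu(S_{\mathfrak e}),\qquad M=\max_x|\bar u(x)-1| .$$

**Lemma 4.2.** *If $M<1/2$, then $1\lesssim u\lesssim1$ and $|E_W|\lesssim R^{-d/2}$.*

*Proof.* By (2.1), $\operatorname{avg}|W|\lesssim R^{-d/2}$. Testing with a constant gives $E_W\le CR^{-d/2}$. Also $\mathsf E_xe^{CR^{-d/2}\mathfrak e}\le2$ for any fixed $C$ and large $R$.

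Put $Y=\int_0^{\mathfrak e}(W(S_t)-E_W)\,dt$ and $U=\max u$. Then $u(x)=\mathsf E_x[e^{-Y}u(S_{\mathfrak e})]$. Apply Hölder's inequality with exponent $1+\delta$ for the factor containing $W$, and a common exponent $q$ for the other two factors. Lemma 4.1 gives $U\lesssim(U^{q-1}\max\bar u)^{1/q}$, so $U\lesssim1$.

Averaging the eigenvalue equation gives $E_W=\operatorname{avg}(Wu)=O(R^{-d/2})$. Finally, by Cauchy–Schwarz, $\bar u(x)^2\le u(x)\,U\,\mathsf E_xe^{Y}\lesssim u(x)$. ∎

For $v=u\varphi$ we have

$$\langle v,Av\rangle=\sum_{\{x,y\}}u(x)u(y)|\varphi(x)-\varphi(y)|^2,\tag{4.1}$$

where the sum is over edges. On $\{M<1/2\}$ this is a uniformly elliptic conductance model. It therefore satisfies Gaussian heat kernel upper bounds [Del99] and has a spectral gap $\gtrsim L^{-2}$. Integrating these bounds in time gives (2.3). It also gives $|A^{-1}(x,y)|\lesssim\langle x-y\rangle^{2-d}$ for the inverse of $A$ on $u^\perp$.

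Write $\partial_w=\partial/\partial W(w)$ and $\mathsf G=(A+\mu)^{-1}$. First order perturbation theory now gives, on $\{M<1/2\}$,

$$|\partial_wE_W|\lesssim L^{-d},\qquad|\partial_wu(x)|\lesssim\langle x-w\rangle^{2-d},\qquad|\partial_w\mathsf G(x,y)|\lesssim\langle x-w\rangle^{2-d}+L^{-d}.\tag{4.2}$$

The exit distribution of $B_R$ has atoms of size $O(R^{1-d})$. Hence $|\partial_w\bar u(x)|\lesssim(R+|x-w|)^{2-d}$, and

$$\Big(\sum_w|\partial_w\bar u(x)|^2\Big)^{1/2}\lesssim R^{(4-d)/2}\le R^{-1/2}.\tag{4.3}$$

Consequently $M^*=\min\{M,1/2\}$ is a globally $CR^{-1/2}$-Lipschitz function of $X$.

**Lemma 4.3.** *For large $R$, $\ \mathbb P(M>1/8)\le2e^{-cR/g^2}$.*

*Proof.* Fix a Lipschitz cutoff $\Theta$, equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. The variables $N_x=(\bar u(x)-1)\Theta(M)$ are stationary and sum to zero, so they are centred. By (4.3) they are $CgR^{-1/2}$-Lipschitz in $V$. Gaussian concentration gives

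$$\mathbb P(1/16<M\le1/4)\le2L^de^{-cR/g^2}<1/2,\qquad\mathbb P(|M^*-\mathbb EM^*|>1/32)\le2e^{-cR/g^2}.$$

Here we used $L\le L_0$ and took $R$ large. Together, these bounds exclude $\mathbb EM^*\in(3/32,7/32)$.

They remain valid, on the same torus, for every coupling in $(0,g]$. Since $\mathbb EM^*$ is continuous in the coupling and vanishes at $0$, we obtain $\mathbb EM^*\le3/32$. The second bound finishes the proof. ∎

Put $r=\rho^{-1/(8d)}$ and $\bar E=\mathbb E[E_W\Theta(M)]$. Define the local approximations

$$u^\flat(x)=\mathbb E\big[u(x)\Theta(M)\mid V_{B_r(x)}\big],\qquad\mathsf G^\flat(x,y)=\mathbb E\big[\mathsf G(x,y)\Theta(M)\mid V_{B_r(x)\cup B_r(y)}\big].$$

**Lemma 4.4.** *Very likely, $|E_W-\bar E|\le\rho^{-\delta}L^{-d/2}$. If $L\ge r$, then very likely $u-u^\flat$ and $\mathsf G-\mathsf G^\flat$ are bounded entrywise by $\rho^{-\delta}r^{-1/2}$.*

*Proof.* For a Lipschitz function $Z$ of $V$, the $L^p$ Poincaré inequality [Pis86] states that

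$$\|Z-\mathbb E[Z\mid V_B]\|_p\le C_p\big\||\nabla_{B^c}Z|\big\|_p .$$

Apply it to the three quantities multiplied by $\Theta(M)$. By (4.2), their gradients contribute $O(L^{-d/2})$, $O(r^{-1/2})$ and $O(r^{-1/2})$ respectively. The gradient of $\Theta(M)$ contributes $O(\mathbb P(M>1/4)^{1/p})$, which is at most $L_0^{-d}$ if $R$ is large in terms of $p$. Markov's inequality with $p$ large concludes the proof. ∎

This completes the proof of Proposition 2.2.

*Proof of Lemma 2.3.* The variable $(u(x)-1)\Theta(M)$ is centred and $O(g)$-Lipschitz in $V$. Hence $\varpi=(\operatorname{avg}|u-1|^2)^{1/2}\to0$ in probability.

Let $v=u\varphi=(A-\eta\zeta)^{-1}e_k$. Then $\|v\|\lesssim\eta^{-1}$, and $\|\nabla\varphi\|^2\lesssim\eta^{-1}$ by (4.1). Test the equation for $v$ against $ue_{k'}$, use (4.1), and replace $u$ by $1$. This gives

$$(\omega(k')-\eta\zeta)\langle e_{k'},v\rangle=\langle e_{k'},e_k\rangle+O(\varpi).\qquad∎$$

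## 5 Averaging over rare events

We use the following standard weak-$L^1$ bound; compare [AM93, AW15b].

**Lemma 5.1.** *Let $K$ be a matrix with $\operatorname{Im}K<0$, and let $B$ be a set of indices. Then*

$$\operatorname{Leb}\big\{t\in\mathbb R:\|((K+t1_B)^{-1})_{BB}\|>\lambda\big\}\le C_{|B|}/\lambda .$$

*Proof.* For $a$ supported in $B$, the function $t\mapsto\langle a,(K-t1_B)^{-1}a\rangle$ is the Stieltjes transform of a positive measure of mass $\|a\|^2$. The weak-type bound for such transforms and polarisation give the claim. ∎

Let $B=B_{2R}(y)$ and $G=(K+X1_B)^{-1}$, where $K$ does not depend on $V_B$ and $\operatorname{Im}K\le-\eta$. Let $\phi$ be the Gaussian density of $V_B$. On the set $\{\|X\|_B\ge\sigma_2\}$, the measure $(1+\|V\|_B)^3\phi\,dV_B$ is at most $g^{-O(1)}\rho^{1-4\delta}$ times the standard Gaussian measure in the variable $X_B$. Apply Lemma 5.1 to the constant mode of $X_B$, and use $\|G\|\le1/\eta$. We obtain

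$$\int_{\|X\|_B\ge\sigma_2}(1+\|V\|_B)^3(1+\|G_{BB}\|)^s\,\phi\,dV_B\le\rho^{1-9\delta/2}.\tag{5.1}$$

This holds for $s<1$ and all $\eta>0$, and for $s=1$ and $\eta\ge\rho^2$.

Let $V'$ agree with $V$ outside $B$. On $B$, let it be an independent Gaussian vector conditioned to lie in $[-1,1]^B$. The conditioning event has probability bounded below. Primes will refer to this configuration.

*Proof of Lemma 2.4.* We have $\psi=\psi'-G(X-X')\psi'$, and $\psi'$ is independent of $V_B$. Also $|D(y)|\le\|X\|_B$, and $D(y)=0$ unless $\|X\|_B\ge\sigma_2$. Apply (5.1), and then use $\mathbb E|\psi'(y')|^s\lesssim\mathbb E|\psi(y')|^s$. ∎

*Proof of Proposition 2.5.* Regard $F_s$ as a function of the two arguments $V$ and $b$. Then

$$\partial_sF_s=-\frac ig\sum_yb_y\,\partial_{V(y)}F_s .$$

We fix $y$ and integrate by parts in $V(y)$ with $b$ held fixed.

Let $\kappa'_x\le\kappa_x$ be the rates computed with $V_B=0$. By the soft threshold in their definition, these are also the rates of $V'$. They agree with $\kappa_x$ outside $B^+=B_{4R}(y)$, and $\kappa'_y=0$. Realise $b=b'\vee b''$, where $b'$ and $b''$ are conditionally independent with rates $\kappa'$ and $\kappa-\kappa'$. Then $b_y=b''_y$. Moreover, the law of $(V',b')$ is bounded by a constant times that of $(V,b)$.

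Given $(V',b')$, the pair $(V_B,b''_{B^+})$ has density

$$q=\phi(V_B)\prod_{x\in B^+}\big(1-e^{-(\kappa_x-\kappa'_x)}\big)^{b''_x}\,e^{-(\kappa_x-\kappa'_x)(1-b''_x)} .$$

If $b''_y=1$, the factor with $x=y$ vanishes unless $\|X\|_B\ge\sigma_2$. In that case, therefore,

$$|\partial_{V(y)}q|\lesssim g^{-3}(1+|V(y)|)\,\phi(V_B)\,1_{\{\|X\|_B\ge\sigma_2\}} .$$

The value $F'_s=F_s(V',b')$ does not depend on $V_B$. Hence

$$\mathbb E\big[b_y\partial_{V(y)}F_s\mid V',b'\big]=-\sum_{b'':\,b''_y=1}\int(F_s-F'_s)\,\partial_{V(y)}q\;dV_B .$$

The two operators differ by $Y=X-X'-is(b-b')$. The first part of $Y$ is supported in $B$, and the second in $\mathcal D\cap B^+$. For $G=(K+X-isb)^{-1}$, taking imaginary parts gives

$$s\|Ga\|_{\mathcal D}^2\le|\langle a,Ga\rangle|,$$

and the same holds for $G^*$. It follows that $s\|G_{\mathcal D\mathcal D}\|\le1$. It also follows that $s\|1_{\mathcal D}G1_B\|^2$ and $s\|1_BG1_{\mathcal D}\|^2$ are at most $\|G_{BB}\|$.

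The identity $G=G'-G'YG'+G'YGYG'$ now yields

$$|F_s-F'_s|\lesssim(1+\|V\|_B)^2(1+\|G_{BB}\|)\,\|G'f\|_{B^+}\|G'^*f\|_{B^+}.$$

Apply (5.1) for each of the boundedly many values of $b''$. We obtain

$$|\mathbb E[b_y\partial_{V(y)}F_s]|\lesssim g^{-3}\rho^{1-9\delta/2}\,\mathbb E\big[\|Gf\|_{B^+}^2+\|G^*f\|^2_{B^+}\big].$$

Sum over $y$, use $\|G\|\le1/\eta$, and integrate over $s\in[0,\theta]$. ∎

## 6 Computing the damping rate

We prove Proposition 2.6. Put

$$\ell=\rho^{-9/20},\qquad\mu=\ell^{-2},\qquad\mathsf G=(A+\mu)^{-1},\qquad\tilde D=D-i\theta b .$$

Partition the torus into boxes $Q$ with sides between $\ell$ and $2\ell$. We work on the very likely event on which $M\le1/8$ and Lemmas 2.1 and 4.4 hold.

### 6.1 The scattering matrix

Call two points of $\mathcal D$ adjacent if their distance is at most $r$, and call the connected components *clusters*. By (2.2), each cluster has $O(g^{-2})$ sites. Let $\mathsf G^\circ$ be the matrix obtained from $\mathsf G_{\mathcal D\mathcal D}$ by deleting the entries between different clusters. On $\ell^2(\mathcal D)$, define

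$$T=(\tilde D^{-1}+\mathsf G_{\mathcal D\mathcal D})^{-1},\qquad T^\circ=(\tilde D^{-1}+\mathsf G^\circ)^{-1}.$$

Since $\operatorname{Im}\tilde D^{-1}\gtrsim\theta$ and the other terms are real and symmetric, we have $\|T\|,\|T^\circ\|\lesssim1/\theta\lessapprox1$. This is where the damping is used.

The kernel of $\mathsf G^2$ is $\lesssim\langle x-y\rangle^{4-d}e^{-c|x-y|/\ell}$. Schur's test with (2.2) and (2.3) therefore gives

$$\|T-T^\circ\|\lessapprox r^{2-d}+\rho\ell^2\lesssim\rho^{c_0},\qquad\|\mathsf G1_{\mathcal D}\|^2\lessapprox\rho\ell^4 .\tag{6.1}$$

Set $\tau=u\,T^\circ u$ on $\mathcal D$, and $\tau=0$ elsewhere. Define $\tau^\flat$ by the same formula, with $u^\flat$ and $\mathsf G^\flat$ in place of $u$ and $\mathsf G$. We set $\tau^\flat=0$ on any cluster that has more than $g^{-3}$ sites or on which $|X|$ exceeds $g^{-1}$. Then $\tau^\flat$ is a stationary field with range of dependence $\lessapprox r$, and $|\tau^\flat|\lessapprox1_{\mathcal D}$. By Lemma 4.4,

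$$|\tau-\tau^\flat|\lessapprox r^{-1/2}1_{\mathcal D}=\rho^{c_0}1_{\mathcal D}.$$

We define

$$\Sigma=\frac{\mathbb E\,\tau^\flat(0)}{\mathbb E\,u^\flat(0)^2},\qquad\text{so that}\quad|\Sigma|\lessapprox\rho .$$

Apply Hoeffding's inequality on sublattices. Very likely, the averages of $\tau^\flat$ and $(u^\flat)^2$ over every box differ from their means by $\lessapprox(r/\ell)^{d/2}\le\rho^{17/16}$. Consequently,

$$\big|\operatorname{avg}_Q(\tau-\Sigma u^2)\big|\lessapprox\rho^{1+c_0}\qquad\text{for all }Q.\tag{6.2}$$

### 6.2 Slowly varying functions

Let $\|v\|_*=\|v\|+\rho^{-1}\|Av\|$. We claim that, for all $v$ and $v'$,

$$|\langle v,Tv'\rangle-\Sigma\langle v,v'\rangle|\lessapprox\rho^{1+c_0}\|v\|_*\|v'\|_* .\tag{6.3}$$

Write $v=u\varphi$, and let $\bar\varphi$ equal the average $\varphi_Q$ of $\varphi$ on each box $Q$. By (4.1) and Poincaré's inequality,

$$\|\varphi-\bar\varphi\|\lesssim\ell\|\nabla\varphi\|\lesssim\rho^{1/20}\|v\|_* .\tag{6.4}$$

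We need the analogous bound on $\mathcal D$. With $\Pi=\mu\mathsf G$, write

$$v=\mathsf G\sum_{j<d}\Pi^jAv+\Pi^dv .$$

By (6.1), the first term has norm $\lessapprox\rho^{1/2}\ell^2\rho\|v\|_*$ on $\mathcal D$. For the second term we use $\Pi u=u$ and $\Pi^d(x,y)\lesssim\ell^{-d}e^{-c|x-y|/\ell}$. For $x\in Q$ these give

$$|\Pi^dv(x)-u(x)\varphi_Q|^2\lesssim\ell^{-d}\sum_ye^{-c|x-y|/\ell}|\varphi(y)-\varphi_Q|^2 .$$

Each box contains $\lessapprox\rho\ell^d$ defects. Summing over them, and applying Poincaré's inequality on balls around $Q$, we get

$$\|v-u\bar\varphi\|_{\mathcal D}\lessapprox\rho^{1/2+1/20}\|v\|_*,\qquad\|\bar\varphi\|_{\mathcal D}\lessapprox\rho^{1/2}\|v\| .$$

Together with (6.1), this allows us to replace $\langle v,Tv'\rangle$ by $\langle u\bar\varphi,T^\circ u\bar\varphi'\rangle$, within the error in (6.3).

Next, replace $\bar\varphi'(y)$ by $\bar\varphi'(x)$ for $y$ in the cluster of $x$. The two sites lie in equal or neighbouring boxes, so this costs $\lessapprox\rho\ell\|v\|\|\nabla\varphi'\|$, which is again admissible. We are left with $\langle\bar\varphi,\tau\bar\varphi'\rangle$. Now (6.2) and (6.4) prove (6.3).

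### 6.3 Comparison of resolvents

Put $z'=z-E_W$, so that $|z'|\lessapprox\rho$ and $\operatorname{Im}z'\gtrsim\rho^{1+5\delta}$. Define

$$\psi=(A+\tilde D-z')^{-1}f,\qquad q=\tilde D\psi,\qquad\Psi=\psi+\mathsf Gq .$$

Then $q=T\Psi$ and $A\Psi=f+z'\psi-\mu\mathsf Gq$.

Taking imaginary parts in the equation for $\psi$ gives $\theta\|\psi\|_{\mathcal D}^2\le\|\psi\|\le1/\operatorname{Im}z$. Hence $\|q\|\lessapprox\rho^{-1/2}$, and $\|\mathsf Gq\|\lessapprox\ell^2$ by (6.1). It follows that $\|\Psi\|_*\lessapprox\rho^{-1}$.

The function $v=(A+\bar\Sigma-\bar z')^{-1}f$ also satisfies $\|v\|_*\lessapprox\rho^{-1}$. The difference in Proposition 2.6 equals

$$\Sigma\langle v,\psi\rangle-\langle v,q\rangle=\big(\Sigma\langle v,\Psi\rangle-\langle v,T\Psi\rangle\big)-\Sigma\langle v,\mathsf Gq\rangle .$$

By (6.3), this is $\lessapprox\rho^{-1+c_0}+\ell^2\lesssim\rho^{-1+c_0}$.

### 6.4 The lower bound on $\Gamma$

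Let $w=\tilde D^{-1}T^\circ u$, so that $w+\mathsf G^\circ\tilde Dw=u$ on $\mathcal D$. A direct computation gives

$$-\operatorname{Im}\sum_x\tau(x)=\theta\|w\|_{\mathcal D}^2 .$$

By (6.2) and translation invariance, it suffices to exhibit an event of probability $\gtrsim\theta\rho^{(1+2\delta)^2}$ on which $\|w\|_{\mathcal D\cap B_{3R}}\gtrsim1/\theta$, outside the exceptional events above. This gives $\Gamma\gtrsim\rho^{(1+2\delta)^2}$, and hence $\Gamma\ge\rho^{1+5\delta}$.

Choose a finitely supported real $u_0$ with $\langle u_0,-\Delta u_0\rangle<(1+\delta)\sigma\|u_0\|_4^2$. Put

$$P=-(1+2\delta)\sigma\,u_0^2/\|u_0\|_4^2 .$$

Then $\|P\|=(1+2\delta)\sigma$ and $\langle u_0,(-\Delta+P)u_0\rangle<0$. We may assume that $u_0$ is supported in $B_R$.

Write $X=tP+Y$ with $Y\perp P$. The variable $t$ is independent of $Y$, and its density on $[0,1]$ is at least $\rho^{(1+2\delta)^2}$. Impose the following conditions on $Y$:

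- On $B_{5R}$ we have $|Y|\le g$, and $Y\le0$ outside the support of $P$.
- For $3R<|y|\le3R+r$ we have $n_y<\sigma_2$.
- For some $t\in[0,1]$ we have $M\le1/8$.

The first condition has probability bounded below, and the other two have probability tending to one.

Under these conditions the following hold for every $t\in[0,1]$. First, $M<1/2$, by the Lipschitz bound on $M^*$. Second, $\mathcal D\cap B_{3R}$ is a cluster if it is nonempty. Third, $D\le0$ on $B_{3R}$, because $D$ vanishes there unless $t>1/2$.

Let $\lambda(t)$ be the largest eigenvalue of the nonnegative matrix $\mathsf G|D|$ on $B_{3R}$. By (4.2) it is Lipschitz in $t$, since $\mathsf G_{B_{3R}B_{3R}}$ is uniformly positive definite. We have $\lambda(0)=0$. At $t=1$,

$$\langle u_0,(A+\mu+D)u_0\rangle=\langle u_0,(-\Delta+P)u_0\rangle+O(g+|E_W|+\mu)\|u_0\|^2<0$$

for large $R$ and small $g$. The Birman–Schwinger principle gives $\lambda(1)>1$. Hence $|\lambda(t)-1|\le\theta$ on a set of $t$ of measure $\gtrsim\theta$.

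For such $t$, let $\xi\ge0$ be a corresponding eigenvector. Pairing the equation for $w$ with $|D|\xi$ gives

$$\langle|D|\xi,u\rangle=(1-\lambda)\langle|D|\xi,w\rangle-i\theta\lambda\langle\xi,1_{\mathcal D}w\rangle .$$

The left side is $\gtrsim\||D|\xi\|_1\gtrsim\|\xi\|$. Thus $\|w\|_{\mathcal D\cap B_{3R}}\gtrsim1/\theta$, and Proposition 2.6 is proved. ∎

## 7 Localisation

*Proof of Theorem 1.3(2).* Put $s=1-\delta/d$ and $\mu=\rho^{1-7\delta}$. Let $\bar E$ be the constant of the torus $\Lambda_{L_0}$. We identify $B_{L_1}$, where $L_1=\lfloor L_0/4\rfloor$, with a part of this torus.

Fix $z=E+i\eta$ with $E\le\bar E-2\mu$ and $\eta>0$. Write $G_\Omega=(H_\Omega-z)^{-1}$, and first let $\Omega\subset B_{L_1}$.

By the Feynman–Kac formula, the kernel of $((H_W)_\Omega-z)^{-1}$ is bounded in modulus by that of $(H_W-E)^{-1}$. By Proposition 2.2, it is therefore very likely bounded by

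$$J(x-y)=C\langle x-y\rangle^{2-d}e^{-c\sqrt\mu|x-y|}.$$

Lemma 5.1 gives the a priori bound $\mathbb E|G_\Omega(x,y)|^{s'}\lesssim g^{-1}$ for each $s'<1$. It holds even conditionally on all variables other than $V(x)$ and $V(y)$.

Put $p(x)=\mathbb E|G_\Omega(x,0)|^s$. We apply the resolvent identity and Lemma 2.4 on the very likely event. On its complement we use Hölder's inequality with $s'=(1+s)/2$. This gives

$$p(x)\le J(x)^s+C\rho^{1-5\delta}\sum_yJ(x-y)^sp(y)+\rho^{400d}.$$

For small $c'>0$ we have $\sum_xJ(x)^se^{c'\sqrt\mu|x|}\lesssim\mu^{-1-\delta}$, and $\rho^{1-5\delta}\mu^{-1-\delta}\le\rho^\delta$. Iterating the inequality therefore yields

$$p(x)\lesssim e^{-c'\sqrt\mu|x|}+\rho^{400d}.$$

In particular, $p(x)\lesssim\rho^{400d}$ when $|x|=L_1$, uniformly in $\Omega$ and $z$.

We finish with the finite volume argument of [ASFH01]. For any finite $\Omega\subset\mathbb Z^d$ and $|x|>L_1+1$,

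$$G_\Omega(0,x)=\sum G_{\Omega\cap B_{L_1}}(0,y)\,G_\Omega(y',v)\,G_{\Omega\setminus B_{L_1+1}}(v',x).$$

The sum runs over edges $(y,y')$ leaving $B_{L_1}$ and edges $(v,v')$ leaving $B_{L_1+1}$. The two outer factors are independent, and they do not involve $V(y')$ or $V(v)$. Hence

$$\sup_\Omega\mathbb E|G_\Omega(0,x)|^s\le CL_1^{2d}g^{-1}\rho^{400d}\max_{|v'|=L_1+2}\ \sup_\Omega\mathbb E|G_\Omega(v',x)|^s .$$

The prefactor is less than $1/2$. Iteration gives exponential decay of $\mathbb E|(H-z)^{-1}(0,x)|^s$, uniformly in $\eta$. By the Aizenman–Molchanov criterion [AM93, AW15b], the spectrum in $(-\infty,\bar E-2\mu]$ is almost surely pure point, with exponentially decaying eigenfunctions.

Finally, $|E_*-\bar E|+2\mu\lessapprox\rho$. This is less than $\Gamma^{1-\kappa}$ if $\delta$ is small. ∎

## 8 Four dimensions

In $d=4$ the bound (4.3) fails. Theorem 1.4, however, needs only a lower bound on the damping, and this can be proved locally. From the preceding sections we use only Lemma 5.1. We write $(\cdot,\cdot)$ for the bilinear pairing.

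**Lemma 8.1.** *Fix a finite set $B$ and put $r=g^{-3/4}$. Let $|z|\le3g^{3/2}$ with $z\in\mathbb C_+$. Let $N\ge0$ be a potential that vanishes on $B_r$ and is independent of $V_{B_r}$. Then $((H-iN-z)^{-1})_{BB}\to(G_0)_{BB}$ in probability, uniformly in $z$ and $N$.*

*Proof.* By polarisation it suffices to show $Z\to Z_0$, where

$$Z=(c,(H-iN-z)^{-1}c),\qquad Z_0=(c,G_0c),$$

and $c$ is real and supported in $B$. The function $\Phi(Z)=i/(Z-Z_0+i)$ has modulus at most one, so it suffices to prove $\mathbb E\Phi(Z)\to1$.

The average of $X$ over $B_r$ is Gaussian with standard deviation of order $g^{5/2}$. Adding to it a Cauchy variable of scale $\beta=g^{11/4}$ changes its law by $o(1)$ in total variation. Since $\Phi(Z)$ is bounded and analytic in this variable in the lower half plane, Poisson's formula allows us to replace the operator by

$$\mathcal L=H-iN-z-i\beta1_{B_r}.$$

Let $\chi$ be a cutoff, smooth at scale $r$, equal to one on $B_{r/2}$ and supported in $B_{r-1}$. Put

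$$v_0=G_0c,\qquad v_1=G_0(1_{B_r}Xv_0),\qquad v=\chi(v_0-v_1).$$

The residual $a=\mathcal Lv-c$ is supported in $B_r$ and equals

$$a=[-\Delta,\chi](v_0-v_1)-\chi Xv_1-(z+i\beta)v .$$

We have $|v_0(x)|\lesssim\langle x\rangle^{-2}$, $|\nabla v_0(x)|\lesssim\langle x\rangle^{-3}$ and $\mathbb E|v_1(x)|^2\lesssim g^2\langle x\rangle^{-4}\log r$. Hence $\mathbb E\|v\|^2\lesssim\log r$, and

$$\mathbb E\|a\|^2\lesssim r^{-4}+g^2r^{-2}\log r+g^4\log^2r+g^3\log r\lesssim g^3\log r .$$

Now $(c,\mathcal L^{-1}c)=(c,v)-(v,a)+(a,\mathcal L^{-1}a)$. The last term is at most $\|a\|^2/\beta$. It tends to zero in probability, as does $(v,a)$, while $(c,v)\to Z_0$. ∎

*Proof of Theorem 1.4.* Let $f=e_k$ with $|k|\lesssim1/L$. Choose $\delta$ so small that $\rho_1=\rho^{1+5\delta}$ satisfies $g\rho_1L^2\to\infty$. We will find $\eta\ge g\rho_1$ such that

$$\sup_{E\in\mathbb R}\mathbb E\|1_{[E-\eta,E+\eta]}(H)f\|^2\to0 .\tag{8.1}$$

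Since $\eta L^2\to\infty$, this implies the theorem.

**Step 1: energies away from zero.** Put $\varphi=f-(-\Delta+g)^{-1}(Xf)$. Then

$$H\varphi=\omega(k)f+(g-X)(-\Delta+g)^{-1}(Xf).$$

Gaussian moment computations give $\mathbb E\|\varphi-f\|^2\lesssim g^2\log\frac1g$ and $\mathbb E\|H\varphi\|^2\lesssim g^4\log\frac1g$. The mean spectral mass of $f$ outside $[-g^{3/2},g^{3/2}]$ therefore tends to zero. It remains to treat $|E|\le2g^{3/2}$.

**Step 2: resonators.** As in Section 6.4, there is a potential of norm at most $(1+\delta)\sigma$, nonpositive and supported in a cube $B$, with negative energy. Scale it down to a potential $P$ for which $G_0|P|$ has largest eigenvalue one. By the Perron–Frobenius theorem there is $h\ge0$ on $B$ with

$$(1+PG_0)h=0,\qquad\operatorname{avg}_Bh=1 .$$

Tile all but a fraction $O(1/L)$ of the torus with translates $B^j=x_j+B$. Let $h_j$ be the translates of $h$, and put $\tilde f=\sum_jf(x_j)h_j$.

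Let $p$ be a periodic solution of $-\Delta p=1-h$, where $h$ is extended periodically. Then $f-\tilde f=-\Delta(fp)+o(1)$ in $\ell^2$. Writing $-\Delta=H-X$, we see that $f-\tilde f$ has mean spectral mass $o(1)$ in $[-3g^{3/2},3g^{3/2}]$. It thus suffices to prove

$$\eta\,\big|\mathbb E\langle\tilde f,(H-z)^{-1}\tilde f\rangle\big|\to0,\qquad z=E+i\eta .\tag{8.2}$$

Let $\theta\ge g^{1/2}$ tend to zero slowly, and put $\eta=\rho_1\theta^{1/2}$. Write $X_B=P+t1_B+X^\perp$ with $X^\perp\perp1_B$. Define a probability measure $\mathfrak m$ as follows. The variable $t$ has a fixed smooth density $\chi$, positive at zero and supported in $\{|t|\le\delta\sigma/(2|B|^{1/2})\}$. The variable $X^\perp$ is independent of $t$ and uniform on the ball of radius $\theta$.

On the support of $\mathfrak m$ we have $\|X\|_B\le(1+2\delta)\sigma$. Therefore $\rho_1\mathfrak m$ is dominated by the law of $X_B$. We can thus attach marks $b_j\in\{0,1\}$ to the blocks, independently over $j$, so that

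$$\mathbb P(b_j=1,\ X_{B^j}\in\cdot\,)=\rho_1\mathfrak m .$$

Put $G_s=(H-is\sum_jb_j1_{B^j}-z)^{-1}$ and $F_s=\langle\tilde f,G_s\tilde f\rangle$.

**Step 3: inserting the damping.** We have $\partial_sF_s=-i\sum_jb_j\partial_{t_j}F_s$, where $t_j$ is the coordinate $t$ of block $j$. Integrate by parts against $\chi$. As in Section 5, subtract the value $F'_s$ obtained by resampling block $j$, conditioned on $b_j=0$ and $\|X\|_{B^j}\le1$. Then

$$|F_s-F'_s|\lesssim(1+\|(G_s)_{B^jB^j}\|)\,\|G_s'\tilde f\|_{B^j}\|G_s'^*\tilde f\|_{B^j}.$$

On $\{b_j=1\}$ we have $\|(G_s)_{B^jB^j}\|\le1/s$. By Lemma 5.1, the integral of this norm over the support of $\chi$ is $O(\log(2/s))$. Summing over $j$ and integrating in $s$ gives

$$\eta|\mathbb EF_\theta-\mathbb EF_0|\lesssim\rho_1\eta^{-1}\theta\log\tfrac1\theta=\theta^{1/2}\log\tfrac1\theta\to0 .\tag{8.3}$$

**Step 4: absorption.** Put $\psi=G_\theta\tilde f$, and let

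$$\mathcal T_j=\big\{b_j=0,\ \ \|X\|_{B^j}\le\theta,\ \ \|(G_\theta-G_0)_{B^jB^j}\|\le\theta\big\},$$

where $G_0$ is again the free Green's function. With probability $1-o(1)$, no block meeting $B_r(x_j)$ is marked. Lemma 8.1 therefore shows that $\mathbb P(\mathcal T_j)\to1$, uniformly in $j$ and $E$, if $\theta$ tends to zero slowly enough.

Resample block $j$ independently, and use primes for the new configuration. Suppose that the new configuration lies in $\mathcal T_j$, while the original one has $b_j=1$ and $|t_j|\le\theta$. On $B^j$ the two operators differ by $Y=P+O(\theta)$, and $\psi'=(1+G_\theta'Y)\psi$ there. By the symmetry of $G'_\theta$ and the equation for $h$,

$$|(h_j,\psi')|=\big|\big((1+YG_\theta')h_j,\psi\big)\big|\lesssim\theta\|\psi\|_{B^j}.$$

The event $\{b_j=1,\ |t_j|\le\theta\}$ has probability $\gtrsim\rho_1\theta$ and is independent of the new configuration. Hence

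$$\rho_1\sum_j\mathbb E\big[1_{\mathcal T_j}|(h_j,\psi)|^2\big]\lesssim\theta\sum_j\mathbb E\big[b_j\|\psi\|_{B^j}^2\big]\le\mathbb E\operatorname{Im}F_\theta\lesssim\eta^{-1}.$$

Finally, $F_\theta=\sum_j\overline{f(x_j)}\,(h_j,\psi)$. Split each term according to $\mathcal T_j$, and apply Cauchy–Schwarz together with $\|\psi\|\lesssim1/\eta$. This gives

$$\eta\,\mathbb E|F_\theta|\lesssim(\eta/\rho_1)^{1/2}+\max_j\mathbb P(\mathcal T_j^c)^{1/2}\to0 .$$

With (8.3), this proves (8.2) and hence (8.1). ∎
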